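\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newenvironment{claimproof}{\begin{proof}[Proof of claim]}{\end{proof}}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\fw}{\mathsf{fw}}
\newcommand{\rep}{\mathsf{rep}}
\newcommand{\cost}{\mathsf{cost}}
\newcommand{\dist}{\mathsf{dist}}
\newcommand{\same}{\mathsf{same}}
\newcommand{\sym}{\mathbin{\triangle}}

\title{Time-Optimal First-Order Model Checking in Classes of\\ Bounded Twin-Width, Merge-Width, and Flip-Width}
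\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Graph classes of \emph{bounded flip-width} include the sparse classes of bounded expansion, such as planar graphs, and the dense classes of bounded clique-width, twin-width, or merge-width. Dvo\v{r}\'ak, Kr\'al', and Thomas showed that first-order properties can be decided in linear time on classes of bounded expansion.

We extend their theorem to every class $\Cc$ of bounded flip-width. For every first-order formula~$\varphi$, we give a deterministic algorithm that runs in time $\Oh(m)+\Oh_{\Cc,\varphi}(n)$ on $n$-vertex $m$-edge graphs of $\Cc$ and
\begin{itemize}
\item decides whether $\varphi$ holds, or finds a satisfying tuple if $\varphi$ has free variables;
\item lists all the satisfying vertices if $\varphi$ has one free variable.
\end{itemize}
The input consists of the adjacency lists alone. No decomposition is needed.

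Earlier algorithms for twin-width [Bonnet, Kim, Thomass\'e, Watrigant; JACM~'22] and merge-width [Dreier, Toru\'nczyk; STOC~'25] require a decomposition, and for merge-width the best running time with one was quadratic. Without a decomposition, fixed-parameter tractability was proved only recently [Dreier, M\"ahlmann, Toru\'nczyk~'26]. Our algorithm builds on the batched removal of near-twins of [Bonnet, Duron, Pilipczuk, Soko\l{}owski, Toru\'nczyk~'26].
\end{abstract}

\tableofcontents

\section{Introduction}

Containing a fixed pattern, having a dominating set of size $k$, and having diameter at most $k$ are all properties expressible in first-order logic. The \emph{model checking} problem asks whether a graph satisfies a given first-order sentence. On many sparse classes, it can be solved in linear time for every fixed sentence. This was shown by Seese~\cite{Seese96} for bounded degree, by Frick and Grohe~\cite{FG01} for planar graphs, and by Dvo\v{r}\'ak, Kr\'al', and Thomas~\cite{DKT13} for all classes of \emph{bounded expansion}. For the larger family of nowhere dense classes, Grohe, Kreutzer, and Siebertz~\cite{GKS17} obtained time $\Oh(n^{1+\varepsilon})$.

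Several width parameters extend this theory to dense graphs. Bounded clique-width implies bounded \emph{twin-width}~\cite{BKTW22}. Bounded twin-width and bounded expansion both imply bounded \emph{merge-width}, which implies bounded \emph{flip-width}~\cite{DT25,Tor23}. The algorithms designed for these parameters expect a decomposition along with the graph. Given one, model checking takes linear time for clique-width~\cite{CMR00} and twin-width~\cite{BKTW22}. For merge-width it takes cubic time~\cite{DT25}, later improved to quadratic~\cite{BGKM26}. A decomposition for clique-width can be found in time $\Oh(m)+n^{1+o(1)}$~\cite{KS24}. We know of no comparable algorithm for twin-width or merge-width.

Another line of work assumes no decomposition. After structurally sparse classes~\cite{DMS23} and monadically stable classes~\cite{DEM24}, Dreier, M\"ahlmann, and Toru\'nczyk~\cite{DMT26} recently proved that model checking is fixed-parameter tractable on every \emph{monadically dependent} class. This covers all the classes above, with a polynomial running time whose degree does not depend on the sentence. The question that remains is whether the linear-time theorem of~\cite{DKT13} holds for the dense counterparts of bounded expansion.
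\begin{quote}
\emph{Can every first-order property be decided in linear time on classes of bounded twin-width, merge-width, or flip-width, when only the graph is given?}
\end{quote}

Until recently, the answer was unknown even for the property of containing a triangle. Bonnet, Duron, Pilipczuk, Soko\l{}owski, and Toru\'nczyk~\cite{BDPST26} find a triangle in expected time $\Oh(n+m)$ in every class of \emph{linear neighborhood complexity}, a condition implied by bounded flip-width~\cite{BG25}. For $K_4$ and $K_5$, their expected running times are $\Oh(n\log^5 n+m\log n)$ and $\Oh(n\log^9 n+m\log^5 n)$.

Their key idea is that grouping the vertices by their neighborhoods in a small set exposes linearly many \emph{near-twins}, that is, pairs of vertices whose neighborhoods differ in a bounded number of places. Hence a constant fraction of the vertices can be removed at once. If each round only scans vertices of low degree, then all the rounds together take linear time.

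\subsection{Our results}

We use this idea to answer the question positively. Graphs may carry a fixed number of \emph{colors} (unary predicates), to which formulas can refer.

\begin{theorem}\label{thm:main}
Let $\Cc$ be a graph class of bounded flip-width, and $\varphi(\bar x)$ be a first-order formula. There is a deterministic algorithm that, given the adjacency lists of a colored $n$-vertex $m$-edge graph $G$ from~$\Cc$, runs in time $\Oh(m)+\Oh_{\Cc,\varphi}(n)$ and outputs a tuple satisfying $\varphi$ in $G$, or reports that there is none. In particular, if $\varphi$ is a sentence, it decides whether $G\models\varphi$. If $\varphi$ has one free variable, it outputs all the vertices satisfying $\varphi$.
\end{theorem}

The constant in the term $\Oh(m)$ depends on neither the class nor the formula. To our knowledge, linear time was not known for bounded twin-width, nor for bounded merge-width even with a decomposition. Theorem~\ref{thm:main} applies to fewer classes than the theorem of~\cite{DMT26}; what it gains is the optimal running time.

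\begin{corollary}\label{cor:patterns}
Let $\Cc$ be a class of bounded twin-width, merge-width, or flip-width, and $k$ be an integer. On graphs of $\Cc$, each of the following takes deterministic time $\Oh(m)+\Oh_{\Cc,k}(n)$: finding a copy or an induced copy of a given $k$-vertex graph, finding a dominating set of size at most $k$, and listing the vertices of eccentricity at most $k$.
\end{corollary}

On these classes, this removes the randomness and the logarithmic factors from the clique algorithms of~\cite{BDPST26}, and extends them to all patterns. One should not expect the same under linear neighborhood complexity alone: there is such a class on which \textsc{$k$-Clique} has no $f(k)n^{o(k/\log k)}$-time algorithm, assuming the Exponential Time Hypothesis~\cite{BDPST26}.

\medskip

A vertex cannot be discarded just because it has a near-twin, since a formula may tell the two apart. Instead, we use near-twins to find out which vertices \emph{can} be discarded. Write $u\equiv^p_A v$ if $u$ and $v$ satisfy the same formulas of quantifier rank at most $p$ with any number of parameters from the set~$A$. The proof has three ingredients.
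\begin{enumerate}
\item For every $\delta>0$, we find in linear time a set $R$ of $\Oh(\delta n)$ vertices such that every other vertex has a near-twin in $R$ (Section~\ref{sec:cover}).
\item For nonempty $A$, the relation $\equiv^p_A$ has $\Oh_{\Cc,p}(|A|)$ classes of vertices (Section~\ref{sec:count}).
\item For $A\supseteq R$, these classes can be computed in time $\Oh_{\Cc,p,\delta}(n)$ (Section~\ref{sec:compute}). Indeed, the differences between near-twins form a structure of bounded expansion. This structure does not determine the graph, as it omits the edges inside $R$. Yet it defines $\equiv^p_A$, because the omitted information cancels out when two tuples are compared.
\end{enumerate}
We then restrict each quantifier to one vertex per class. The constant in the second item does not depend on $\delta$, so for small $\delta$ only a small fraction of the vertices remain. They induce a subgraph of the input, so we can repeat with the same constants (Section~\ref{sec:wrap}).

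The first ingredient replaces the random sample of~\cite{BDPST26} with a greedy choice. As a by-product, their linear-time construction of sd-degeneracy sequences becomes deterministic.

\begin{theorem}\label{thm:sdd}
For every class $\Cc$ of linear neighborhood complexity, an sd-degeneracy sequence of width $\Oh_\Cc(1)$ of a given graph of $\Cc$ can be computed in deterministic time $\Oh(m)+\Oh_\Cc(n)$.
\end{theorem}

Several other earlier ideas enter the proof. Near-twins were used for model checking on interpretations of bounded-degree graphs in~\cite{GHOLR20}. Gajarsk\'y, Gorsky, and Kreutzer~\cite{GGK22} reduced model checking to testing whether two vertices have the same type. Counting types of fixed rank over a parameter set is central to~\cite{DMT26}, which proves a polynomial bound in monadically dependent classes; we need a linear one. For a single formula, linear bounds were known for bounded expansion~\cite{PST18} and bounded twin-width~\cite{GPPT22}. Our proof for flip-width extends the approach of Bonamy and Geniet~\cite{BG25} to neighborhood complexity. To allow unboundedly many parameters, we use the majority votes of Moran and Yehudayoff~\cite{MY16}, which Eshel and Kaplan~\cite{EK21} applied to the definability of types.

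\section{Preliminaries}

Graphs are finite, simple, undirected, and nonempty. We write $[n]=\{1,\dots,n\}$, and $X\sym Y$ for the symmetric difference of two sets. Algorithms run on a word RAM with words of $\Theta(\log n)$ bits. Subscripts of $\Oh$ list what the hidden constant depends on.

\subsection{Neighborhood complexity and near-twin covers}

The \emph{trace} of a vertex $v$ on a set $A$ is $N(v)\cap A$. A graph has \emph{$c$-linear neighborhood complexity} if its vertices have at most $c|A|$ distinct traces on every nonempty set $A$. This property passes to induced subgraphs. A class has \emph{linear neighborhood complexity} if one value of $c$ works for all its graphs. An \emph{sd-degeneracy sequence} of width $d$ reduces a graph to a single vertex by steps $(u,v)$, where $u\ne v$ satisfy $|N(u)\sym N(v)|\le d$ in the current graph and $u$ is deleted.

A \emph{near-twin cover} of a graph $H$ of \emph{width} $d$ is a triple $(S,R_0,R)$ with $S,R_0\subseteq R\subseteq V(H)$ such that, for every $u\notin R$,
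\begin{itemize}
\item exactly one vertex of $R_0$, denoted by $\rep(u)$, has the same trace on $S$ as $u$, and
\item $|N(u)\sym N(\rep(u))|\le d$.
\end{itemize}
Its \emph{size} is $|R|$, which is always positive. We set $\rep(u):=u$ for $u\in R$, and
\[D(u):=N(u)\sym N(\rep(u))\qquad\text{for every }u\in V(H).\]
We also partition $V(H)\setminus R$ according to the traces on $R$, and choose one vertex in each part. For $u\notin R$, let $\sigma(u)$ be the vertex chosen in the part of $u$. For $u\in R$, let $\sigma(u):=u$. Whenever a cover is the input or the output of an algorithm, it comes with $\rep$, $\sigma$, and the sets $D(u)$.

\subsection{Logic and types}

A \emph{$\kappa$-colored graph} is a graph with $\kappa$ unary predicates, which may overlap. It is \emph{from} $\Cc$ if the underlying graph belongs to $\Cc$. All formulas are first-order, and $E$ denotes adjacency. We use two notions of type.

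Let $\Phi$ be a nonempty finite set of formulas $\varphi(\bar x;\bar y)$, with $|\bar y|=\ell\ge1$. The \emph{$\Phi$-type} of a tuple $\bar u$ over a set $A$ is
\[\{(\varphi,\bar a)\in\Phi\times A^\ell : G\models\varphi(\bar u;\bar a)\}.\]

The second notion does not limit the number of parameters. For tuples of equal length, we write $\bar u\equiv^0_A\bar u'$ if they satisfy the same atomic formulas with parameters from $A$. We write $\bar u\equiv^{p+1}_A\bar u'$ if for every vertex $v$ there is a vertex $v'$ with $\bar uv\equiv^p_A\bar u'v'$, and for every $v'$ there is such a $v$. By the Ehrenfeucht--Fra\"iss\'e theorem, $\bar u\equiv^p_A\bar u'$ holds exactly when the two tuples satisfy the same formulas of quantifier rank at most $p$ with parameters from $A$.

The distance between two tuples is the least distance between an entry of one and an entry of the other. It is infinite if a tuple is empty. We need a standard consequence of Gaifman's theorem.

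\begin{lemma}[Locality~\cite{Gai82}]\label{lem:local}
For every $p$ there is $r\ge 1$ such that for all $\kappa,\ell$ there is $h$ with the following property. In every $\kappa$-colored graph, each tuple $\bar u$ of length at most $\ell$ can be given a label $\lambda(\bar u)\in[h]$, which determines its length, so that the following holds. If $\varphi$ has quantifier rank at most $p$ and $\bar u,\bar v$ are at distance more than $r$, then the truth of $\varphi(\bar u,\bar v)$ in this graph depends only on $\varphi$, $\lambda(\bar u)$, and~$\lambda(\bar v)$.
\end{lemma}

Indeed, in a fixed graph, $\varphi$ is equivalent to a local formula whose radius depends only on $p$. The neighborhood of two distant tuples is the disjoint union of their neighborhoods. So one can take for $\lambda(\bar u)$ the type, of large enough rank, of $\bar u$ in its own neighborhood. It will matter that $r$ does not depend on $\kappa$.

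\subsection{Flip-width and bounded expansion}

A \emph{$k$-flip} of a graph $G$ is obtained by partitioning $V(G)$ into at most $k$ parts and complementing the adjacency between some pairs of parts, where a part may be paired with itself. The \emph{flipper game} of radius $r$ and width $k$ starts with $G_0:=G$ and a vertex $v_0$ chosen by the runner. In round $i$, the flipper announces a $k$-flip $G_i$ of $G$. The runner then moves to a vertex $v_i$ at distance at most $r$ from $v_{i-1}$ in $G_{i-1}$, and loses if $v_i$ is isolated in $G_i$. The least $k$ for which the flipper can force a win is denoted by $\fw_r(G)$. A class has \emph{bounded flip-width} if $\fw_r$ is bounded on it for every $r$~\cite{Tor23}.

We use the game only through the following lemma on \emph{hideouts}, whose proof we recall.

\begin{lemma}[\cite{Tor23}]\label{lem:hideout}
Let $\fw_r(G)\le k$, $b\ge1$, and $A\subseteq V(G)$ with $|A|>b$. There are a $k$-flip $G'$ of $G$ and a set $Z\subseteq A$ of size $b+1$ such that, in $G'$, the ball of radius $r$ around each vertex of $Z$ contains at most $b$ vertices of $A$.
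\end{lemma}
\begin{proof}
Call a vertex of $A$ \emph{rich} in a flip if its ball contains more than $b$ vertices of $A$. Rich vertices are not isolated. If the lemma fails, then in every $k$-flip all but at most $b$ vertices of $A$ are rich. The runner starts on a vertex that is rich in $G_0$. From a vertex rich in $G_{i-1}$, the runner can reach more than $b$ vertices of $A$, one of which is rich in $G_i$. So the runner never loses, a contradiction.
\end{proof}

For a formula $\eta(x,y)$ and a colored graph $G$, let $\eta(G)$ be the graph on $V(G)$ in which distinct $u,v$ are adjacent if $\eta(u,v)$ or $\eta(v,u)$ holds.

\begin{theorem}[\cite{Tor23}]\label{thm:fw}
Let $\Cc$ be a class of bounded flip-width.
\begin{enumerate}
\item[(a)] For every formula $\eta(x,y)$, the induced subgraphs of the graphs $\eta(G)$, where $G$ is a colored graph from $\Cc$, form a class of bounded flip-width.
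\item[(b)] If the graphs of $\Cc$ exclude some fixed $K_{t,t}$ as a subgraph, then $\Cc$ has bounded expansion.
\item[(c)] For every formula $\varphi(\bar x;\bar y)$, the set systems $\{\{\bar a: G\models\varphi(\bar u;\bar a)\}:\bar u\in V(G)^{|\bar x|}\}$, where $G$ is a colored graph from $\Cc$, have bounded VC dimension.
\end{enumerate}
\end{theorem}

Item (c) says that $\Cc$ is monadically dependent; see~\cite{BS85} for the equivalence with the definition by transductions. By (a), we may assume that $\Cc$ is closed under induced subgraphs.

All we need about bounded expansion is linear-time quantifier elimination. In the \emph{Gaifman graph} of a structure, two distinct elements are adjacent if they occur together in a tuple of some relation.

\begin{theorem}[\cite{DKT13}; see also~\cite{KazS20}]\label{thm:qe}
Let $\Dc$ be a class of bounded expansion, and $\theta(\bar x)$ be a formula over unary and binary relation symbols. There is a quantifier-free formula $\theta'(\bar x)$ over unary relation symbols and unary function symbols with the following property. Given an $n$-element structure $\Gamma$ whose Gaifman graph is in $\Dc$, one can compute in time $\Oh_{\Dc,\theta}(n)$ a structure $\Gamma'$ on the same universe such that $\theta$ in $\Gamma$ and $\theta'$ in $\Gamma'$ are satisfied by the same tuples.
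\end{theorem}

\subsection{Majority votes}

The \emph{majority} of sets $F_1,\dots,F_t$ is the set of elements that belong to $F_i$ for more than $t/2$ indices~$i$. The next lemma is the core of the compression scheme of Moran and Yehudayoff. Their argument is reproduced in Appendix~\ref{app:majority}.

\begin{lemma}[\cite{MY16}]\label{lem:majority}
For every $d$ there are $s,t\ge1$ with the following property. Let $\Fc$ be a set system of VC dimension at most $d$ on a finite nonempty set $\Omega$, and let $\Fc_0\subseteq\Fc$. Suppose that for every $F\in\Fc$ and all $\omega_1,\dots,\omega_s\in\Omega$, some member of $\Fc_0$ agrees with $F$ on $\omega_1,\dots,\omega_s$. Then every $F\in\Fc$ is the majority of $t$ members of $\Fc_0$, with repetitions allowed.
\end{lemma}

\section{Finding a near-twin cover deterministically}\label{sec:cover}

As in~\cite{BDPST26}, we group the vertices by their traces on a small set $S$. We build $S$ in one pass, keeping a vertex if it splits the current groups substantially. The set $B$ below will consist of the vertices whose adjacency lists are too long to read.

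\begin{lemma}\label{lem:cover}
For all $c\ge1$ and $\delta>0$ there are an integer $d$ and an algorithm with the following behavior. Its input is the vertex set $[n]$ of a graph $H$ of $c$-linear neighborhood complexity, a set $B\subseteq[n]$, and the adjacency lists of the vertices outside $B$, of total length $e$. In time $\Oh(e)+\Oh_{c,\delta}(n)$, it outputs a near-twin cover of $H$ of width $d$ and size at most $|B|+2\delta n+1$.
\end{lemma}
\begin{proof}
Choose an integer $K\ge 1$ with $(c+1)(1+\ln K)/K\le\delta$, and set $d:=\lceil 2K/\delta\rceil$. Let $L:=V(H)\setminus B$. We may assume $L\neq\emptyset$, as otherwise we can take $R=V(H)$.

We maintain a set $S$, initially empty, and the partition $\Pc$ of $L$ according to the traces on $S$. For a vertex $w$, let
\[\cost(w):=\sum_{P\in\Pc}\min\bigl(|P\cap N(w)|,\,|P\setminus N(w)|\bigr).\]
We consider each $w\in V(H)$ once. If at that moment $\cost(w)\ge K$, we add $w$ to $S$ and refine $\Pc$.

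After this pass, let $M_P$ be the majority of the sets $N(u)$, $u\in P$, for each $P\in\Pc$. Pick $r_P\in P$ minimizing $|N(r_P)\sym M_P|$, and let $R_0:=\{r_P:P\in\Pc\}$. Call $u\in P$ an \emph{outlier} if $|N(u)\sym N(r_P)|>d$. Let $R$ consist of $B$, $S$, $R_0$, and the outliers. We output $(S,R_0,R)$.

\medskip
\textbf{Correctness.}
By construction, this is a near-twin cover of width $d$, with $\rep(u)=r_P$ for $u\in P\setminus R$. It remains to bound its size.

\begin{claim}
$|S|\le n(1+\ln K)/K$.
\end{claim}
\begin{claimproof}
When a part is split into two nonempty parts, the smaller of which has $x$ elements, give this split the weight $\min(x,K)$. The splits caused by one vertex of $S$ have total weight at least~$K$.

The parts that ever appear form a binary tree under inclusion. Those of size at least $j$ form a subtree, whose leaves are disjoint sets and hence number at most $n/j$. A split whose smaller side has at least $j$ elements is a branching node of this subtree. So there are at most $n/j$ such splits. Therefore the total weight is at most $\sum_{j=1}^K n/j\le n(1+\ln K)$.
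\end{claimproof}

We have $|R_0|=|\Pc|\le c|S|+1$, and thus $|S|+|R_0|\le\delta n+1$.

Refining $\Pc$ never increases a cost, since $\min(x,y)+\min(x',y')\le\min(x+x',y+y')$. Moreover, the vertices of $S$ have cost $0$. Hence every final cost is less than $K$. By the choice of $r_P$ and the triangle inequality,
\begin{equation}\label{eq:total}
\sum_{P\in\Pc}\sum_{u\in P}|N(u)\sym N(r_P)|\le 2\sum_{P\in\Pc}\sum_{u\in P}|N(u)\sym M_P|=2\sum_{w\in V(H)}\cost(w)\le 2Kn.
\end{equation}
So there are at most $2Kn/d\le\delta n$ outliers, and $|R|\le|B|+2\delta n+1$.

\medskip
\textbf{Time.}
Transposing the given lists yields $N(w)\cap L$ for all $w$ in time $\Oh(n+e)$. We store the part of each vertex and the size of each part. Only the parts meeting $N(w)$ contribute to $\cost(w)$ or are split by $w$. So, as usual in partition refinement~\cite{PT87}, handling $w$ takes time $\Oh(1+|N(w)\cap L|)$.

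For each part $P$, counting occurrences in the lists of its vertices gives $M_P$. A second scan gives the numbers $|N(u)\sym M_P|=|N(u)|+|M_P|-2|N(u)\cap M_P|$. This takes time $\Oh(n+e)$ overall.

The set $N(u)\sym N(r_P)$ is computed in time $\Oh(1+|N(u)|+|N(r_P)|)$, and we have $|N(r_P)|\le|N(u)|+|N(u)\sym N(r_P)|$. By~\eqref{eq:total}, these times add up to $\Oh(e+Kn)$. Finally, since $V(H)\setminus R\subseteq L$, one more pass of partition refinement gives $\sigma$ in time $\Oh(n+e)$.
\end{proof}

We will apply Lemma~\ref{lem:cover} to smaller and smaller induced subgraphs. The following variant of the degree argument of~\cite{BDPST26} bounds the total length of the lists that we read.

\begin{lemma}\label{lem:schedule}
Let $G$ have $n$ vertices and $m$ edges, and let $0<\delta\le1/4$. Let $V(G)=U_1\supseteq U_2\supseteq\cdots$ be sets whose sizes $n_i$ satisfy $n_{i+1}\le\sqrt\delta\,n_i$. Let $B_i$ consist of $\lceil\delta n_i\rceil$ vertices of $U_i$ with the largest degrees in $G$. Then
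\[\sum_i n_i\le 2n\qquad\text{and}\qquad\sum_i\sum_{u\in U_i\setminus B_i}\deg_G(u)\le4m.\]
\end{lemma}
\begin{proof}
The first bound holds since $n_{i+1}\le n_i/2$. Let $d_1\ge\dots\ge d_n$ be the degrees of $G$. The $j$th largest degree of a vertex of $U_i$ is at most $d_j$. So the $i$th inner sum is at most the sum of the $d_j$ with $\delta n_i<j\le n_i$. As $n_{i+2}\le\delta n_i$, each $j$ lies in at most two of these ranges. The total is at most $2\sum_j d_j=4m$.
\end{proof}

To use this lemma, we sort the vertices by degree once, with counting sort, and keep each $U_i$ in that order. We also keep an array storing the position of each vertex in the current $U_i$, if it has one. Then $B_i$ and the adjacency lists in $G[U_i]$ of the vertices of $U_i\setminus B_i$ are obtained by filtering the original lists. Over all $i$, this and the calls to Lemma~\ref{lem:cover} take time $\Oh(m)+\Oh_{c,\delta}(n)$. If $\delta n_i\ge1$, the resulting cover of $G[U_i]$ has size
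\begin{equation}\label{eq:size}
|R|\le\lceil\delta n_i\rceil+2\delta n_i+1\le5\delta n_i.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:sdd}]
Take $\delta:=1/25$, so that $5\delta=\sqrt\delta$. While $n_i\ge25$, compute a cover of $G[U_i]$ as above, output the steps $(u,\rep(u))$ for $u\in U_i\setminus R$, and set $U_{i+1}:=R$. Then finish arbitrarily. Deleting vertices does not increase symmetric differences, so the width is at most $\max(d,25)$. By~\eqref{eq:size}, Lemma~\ref{lem:schedule} applies and gives the running time.
\end{proof}

\section{Counting types in classes of bounded flip-width}\label{sec:count}

Throughout this section, $\Cc$ is a class of bounded flip-width. Our goal is the following bound. None of the objects in its proof has to be computed.

\begin{theorem}\label{thm:types}
For all $p$ and $\kappa$ there is $\tau$ such that, for every $\kappa$-colored graph $G$ from $\Cc$ and every nonempty $A\subseteq V(G)$, the relation $\equiv^p_A$ has at most $\tau|A|$ classes on $V(G)$.
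\end{theorem}

\subsection{Boundedly many parameters}

\begin{lemma}\label{lem:phi}
For every finite set $\Phi$ of formulas $\varphi(x;\bar y)$, where $x$ is a single variable, there is $c$ such that the vertices of a colored graph $G$ from $\Cc$ have at most $c|A|$ distinct $\Phi$-types over any nonempty set $A\subseteq V(G)$.
\end{lemma}
\begin{proof}
Let $\ell:=|\bar y|$. Suppose that the formulas of $\Phi$ use $\kappa$ colors and have quantifier rank at most~$p$. We fix constants in the following order:
\begin{itemize}
\item $r$ is given by Lemma~\ref{lem:local} for $p$;
\item $k$ is an upper bound on $\fw_{(2\ell+1)r}$ on $\Cc$;
\item $h$ is given by Lemma~\ref{lem:local} for $\kappa+k$ colors and tuples of length at most $\ell+1$;
\item $b:=(\ell+1)h\ell$ and $c_0:=h^{(b^2+b+1)^\ell}$.
\end{itemize}
Let $t(A)$ be the number of $\Phi$-types of vertices over $A$. If $|A|\le b$, then $t(A)\le2^{|\Phi|b^\ell}$. We show that if $|A|>b$, then $t(A)\le t(A\setminus\{z\})+c_0$ for some $z\in A$. The lemma follows by induction, with $c:=\max(c_0,2^{|\Phi|b^\ell})$.

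Apply Lemma~\ref{lem:hideout} with radius $(2\ell+1)r$ to get a $k$-flip $G'$ and a set $Z\subseteq A$ of size $b+1$. Give $G'$ the colors of $G$ and one new color for each part of the flip. Adjacency in $G$ is defined in $G'$ without quantifiers. So each formula of $\Phi$, evaluated in $G$, is equivalent to a formula of rank at most $p$ evaluated in $G'$. Let $\lambda$ be the labeling given by Lemma~\ref{lem:local} for $G'$.

Let $\dist(v)$ be the distance from $v$ to $Z$ in $G'$, and let $A_j:=\{a\in A:\dist(a)\le jr\}$. Call $v$ \emph{far} if $\dist(v)>(\ell+1)r$, and \emph{close} otherwise. An integer $j$ is a \emph{gap} of $\bar a\in A^\ell$ if no entry of $\bar a$ lies in $A_{j+1}\setminus A_j$. Among any $\ell+1$ nonnegative integers, at least one is a gap of $\bar a$. A gap $j$ divides $\bar a$ into the subtuple $\bar a_{\rm in}$ of entries in $A_j$ and the subtuple $\bar a_{\rm out}$ of entries outside $A_{j+1}$.

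\begin{claim}
For some $z\in Z$, the far vertices have at most $t(A\setminus\{z\})$ distinct $\Phi$-types over $A$.
\end{claim}
\begin{claimproof}
For each $j\in\{0,\dots,\ell\}$ and each label taken by a tuple of length at most $\ell$ over~$A_j$, select one such tuple. The selected tuples have at most $(\ell+1)h\ell=b$ entries in total. So some $z\in Z$ occurs in none of them.

Let $\bar a\in A^\ell$, and take a gap $j\in\{0,\dots,\ell\}$ of $\bar a$. Obtain $\bar a^*$ from $\bar a$ by replacing $\bar a_{\rm in}$ with the tuple selected for $j$ and $\lambda(\bar a_{\rm in})$. Since $\dist(z)=0$, the vertex $z$ does not occur in $\bar a_{\rm out}$, and so it does not occur in $\bar a^*$.

If $v$ is far, then $v\bar a_{\rm out}$ is at distance more than $r$ from every tuple over $A_j$. By Lemma~\ref{lem:local}, $\varphi(v;\bar a)$ and $\varphi(v;\bar a^*)$ have the same truth value for every $\varphi\in\Phi$. As $\bar a^*$ does not depend on $v$, two far vertices with the same $\Phi$-type over $A\setminus\{z\}$ have the same $\Phi$-type over $A$.
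\end{claimproof}

\begin{claim}
The close vertices have at most $c_0$ distinct $\Phi$-types over $A$.
\end{claim}
\begin{claimproof}
Let $\bar a\in A^\ell$, and now take a gap $j\in\{\ell+1,\dots,2\ell+1\}$. If $v$ is close, then $\dist(v)\le jr$, so $v\bar a_{\rm in}$ is at distance more than $r$ from $\bar a_{\rm out}$. By Lemma~\ref{lem:local}, the truth of $\varphi(v;\bar a)$ is determined by $\varphi$, $\bar a$, and $\lambda(v\bar a_{\rm in})$.

Hence the $\Phi$-type of a close vertex $v$ is determined by the map $\bar w\mapsto\lambda(v\bar w)$ on the tuples of length at most $\ell$ over $A_{2\ell+1}$. By the choice of $Z$, we have $|A_{2\ell+1}|\le b(b+1)$. So there are at most $c_0$ such maps.
\end{claimproof}

The two claims give $t(A)\le t(A\setminus\{z\})+c_0$.
\end{proof}

With $\Phi=\{E(x,y)\}$, we recover the fact that $\Cc$ has linear neighborhood complexity~\cite{BG25}. We also get small sets of witnesses.

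\begin{corollary}\label{cor:witness}
For every finite set $\Psi$ of formulas $\psi(x_1,\dots,x_k;\bar y)$ there is $c$ with the following property. For every colored graph $G$ from $\Cc$ and nonempty $B\subseteq V(G)$, there is $B'\supseteq B$ with $|B'|\le c|B|$ such that, for all $\psi\in\Psi$ and all $\bar b$ over $B$, if $\psi(\bar x;\bar b)$ is satisfied in $G$ by some tuple, then it is satisfied in $G$ by a tuple over $B'$.
\end{corollary}
\begin{proof}
Let $\Psi_i$ consist of the formulas $\exists x_{i+1}\dots\exists x_k\,\psi$ for $\psi\in\Psi$, with $x_1,\dots,x_{i-1},\bar y$ regarded as parameter variables. Set $B_0:=B$. Obtain $B_i$ from $B_{i-1}$ by adding one vertex of each $\Psi_i$-type over~$B_{i-1}$, and let $B':=B_k$. By Lemma~\ref{lem:phi}, each step multiplies the size by at most a constant.

Suppose that $u_1,\dots,u_{i-1}\in B_{i-1}$ extend to a solution of $\psi(\bar x;\bar b)$, whose $i$th entry is $v$. Take $u_i\in B_i$ with the same $\Psi_i$-type over $B_{i-1}$ as $v$. Then $u_1,\dots,u_i$ also extend to a solution. We conclude by induction on $i$.
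\end{proof}

\subsection{Arbitrarily many parameters}

The relation $\equiv^p_A$ involves formulas that mention all of $A$ at once. We show that it is nevertheless controlled by a fixed set of formulas over a slightly larger set.

\begin{lemma}\label{lem:code}
For all $\kappa$, $p\ge0$, and $k\ge1$, there are a constant $c$ and a finite set $\Phi$ of formulas $\varphi(x_1,\dots,x_k;\bar y)$, which may use additional colors, with the following property. For every $\kappa$-colored graph $G$ from $\Cc$ and nonempty $A\subseteq V(G)$, one can interpret the additional colors and choose $B\supseteq A$ with $|B|\le c|A|$ so that any two $k$-tuples with the same $\Phi$-type over $B$ are $\equiv^p_A$-equivalent in $G$.
\end{lemma}
\begin{proof}
Here $\equiv^p_A$ always refers to the original $\kappa$ colors. We use induction on $p$, for all $k$ at once. For $p=0$, let $B:=A$ and let $\Phi$ be the set of atomic formulas in $x_1,\dots,x_k,y$.

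To prove the statement for $(p+1,k)$, take the set $\Phi$, the additional colors, and the set $B$ provided for $(p,k+1)$. Let $\Fc$ be the family of the $\Phi$-types over $B$ of all $(k+1)$-tuples. It is a set system on $\Omega:=\Phi\times B^{|\bar y|}$. Its VC dimension is at most the sum of the VC dimensions of the formulas of $\Phi$, which is bounded in terms of $\Cc$ and $\Phi$ by Theorem~\ref{thm:fw}(c). Let $s$ and $t$ be given by Lemma~\ref{lem:majority} for this bound.

Let $\Psi$ be the set of all conjunctions $\bigwedge_{i=1}^s\psi_i(x_1,\dots,x_{k+1};\bar y_i)$, where each $\psi_i$ is a formula of $\Phi$ or the negation of one. Apply Corollary~\ref{cor:witness} to $\Psi$ and $B$. The resulting set $B'$ has size at most a constant times $|A|$. Let $\Fc_0\subseteq\Fc$ consist of the types of the $(k+1)$-tuples with entries in $B'$.

Agreeing with a given $F\in\Fc$ on $s$ given points of $\Omega$ is expressed by a formula of $\Psi$ with parameters from $B$. This formula is satisfied by any tuple of type $F$, and hence by a tuple over~$B'$. So Lemma~\ref{lem:majority} applies: every member of $\Fc$ is the majority of $t$ members of $\Fc_0$.

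Add a color for $B$, write $\bar x=(x_1,\dots,x_k)$, and define
\[
\chi(\bar x;\bar z_1,\dots,\bar z_t):=\exists x_{k+1}\ \forall\bar y\in B^{|\bar y|}\ \bigwedge_{\varphi\in\Phi}\Bigl(\varphi(\bar x,x_{k+1};\bar y)\leftrightarrow\bigvee_{\substack{J\subseteq[t]\\|J|>t/2}}\ \bigwedge_{i\in J}\varphi(\bar z_i;\bar y)\Bigr).
\]
It says that some extension of $\bar x$ has, as its $\Phi$-type over $B$, the majority of the types of $\bar z_1,\dots,\bar z_t$. The formula $\chi$ depends on neither $G$ nor $A$. We check that $\{\chi\}$ and $B'$ are as required.

Let $\bar u,\bar u'$ have the same $\{\chi\}$-type over $B'$, and let $v$ be a vertex. The $\Phi$-type of $\bar uv$ over $B$ is the majority of the types of some tuples $\bar c_1,\dots,\bar c_t$ with entries in $B'$. So $\chi(\bar u;\bar c_1,\dots,\bar c_t)$ holds, and hence so does $\chi(\bar u';\bar c_1,\dots,\bar c_t)$. This gives a vertex $v'$ such that $\bar u'v'$ and $\bar uv$ have the same $\Phi$-type over $B$. By induction, $\bar uv\equiv^p_A\bar u'v'$. The same holds with $\bar u$ and $\bar u'$ exchanged, so $\bar u\equiv^{p+1}_A\bar u'$.
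\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:types}]
Apply Lemma~\ref{lem:code} with $k=1$. The number of classes of $\equiv^p_A$ is at most the number of $\Phi$-types of vertices over $B$. By Lemma~\ref{lem:phi}, this is $\Oh_{\Cc,p,\kappa}(|B|)=\Oh_{\Cc,p,\kappa}(|A|)$.
\end{proof}

\section{Computing types in graphs given with a near-twin cover}\label{sec:compute}

The next algorithm does not receive the edges of the graph, and its running time does not depend on their number.

\begin{theorem}\label{thm:compute}
Let $\Cc$ have bounded flip-width, and fix $p,\kappa,d$. There is an algorithm whose input consists of the vertex set $[n]$ and the colors of a $\kappa$-colored graph $H$ from $\Cc$, a near-twin cover $(S,R_0,R)$ of $H$ of width $d$, and a set $A$ with $R\subseteq A\subseteq V(H)$. In time $\Oh_{\Cc,p,\kappa,d}(n)$, it outputs the partition of $V(H)$ into the classes of $\equiv^p_A$.
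\end{theorem}

We reduce this to the following statement on sparse structures, proved in Section~\ref{sec:equiv}.

\begin{lemma}\label{lem:equiv}
Let $\Dc$ have bounded expansion, and let $\theta(x,y)$ be a formula over unary and binary relation symbols. Given a structure on $[n]$ whose Gaifman graph is in $\Dc$ and in which $\theta$ defines an equivalence relation, one can compute the equivalence classes in time $\Oh_{\Dc,\theta}(n)$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:compute}]
We build a structure $\Gamma$ on $V(H)$, in time $\Oh_{\kappa,d}(n)$. Its unary relations are the colors of $H$ and the set $A$. Its binary relations are the graph of the function $\sigma$ and the relation $D(u,v)$, which holds if $v\in D(u)$.

\begin{claim}
The Gaifman graph of $\Gamma$ belongs to a class of bounded expansion that depends only on $\Cc$ and $d$.
\end{claim}
\begin{claimproof}
Color $H$ with $S$, $R_0$, $R$, and $T:=\sigma(V(H)\setminus R)$. For a color $X$, let $\same_X(x,z)$ be the formula $\forall w\in X\,(E(x,w)\leftrightarrow E(z,w))$. Writing $\oplus$ for exclusive or, the Gaifman graph of $\Gamma$ is $\eta(H)$, where $\eta(x,y)$ is the fixed formula
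\[
x\notin R\ \wedge\ \Bigl[\bigl(y\in T\wedge\same_R(x,y)\bigr)\ \vee\ \exists z\in R_0\,\bigl(\same_S(x,z)\wedge(E(x,y)\oplus E(z,y))\bigr)\Bigr].
\]
By Theorem~\ref{thm:fw}(a), the graphs arising in this way form a class of bounded flip-width. Each of them has an orientation with out-degrees at most $d+1$, and so excludes $K_{2d+3,2d+3}$ as a subgraph. We conclude by Theorem~\ref{thm:fw}(b).
\end{claimproof}

\begin{claim}
For all $j\ge 0$ and $k\ge1$, the relation $\equiv^j_A$ on the $k$-tuples of $H$ is defined in $\Gamma$ by a formula $\theta_{j,k}$ that depends only on $j$, $k$, and $\kappa$.
\end{claim}
\begin{claimproof}
For all vertices $u,v$, equal or not, the definition of $D$ gives
\[E(u,v)=D(u,v)\oplus E(\rep(u),v).\]
Suppose that $\sigma(u)=\sigma(u')$ and $\sigma(v)=\sigma(v')$. Then $u,u'$ are equal, or they both lie outside $R$ and have the same trace on $R\supseteq S$. In both cases, $\rep(u)=\rep(u')$. This vertex lies in $R$, on which $v$ and $v'$ have the same trace. So $E(\rep(u),v)=E(\rep(u'),v')$, and therefore
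\begin{equation}\label{eq:cancel}
E(u,v)\oplus E(u',v')=D(u,v)\oplus D(u',v').
\end{equation}

We claim that $\bar u\equiv^0_A\bar u'$ holds in $H$ if and only if, for all $i,i'\in[k]$ and $a\in A$:
\begin{enumerate}
\item[(i)] $u_i$ and $u'_i$ have the same colors, $u_i=u_{i'}\leftrightarrow u'_i=u'_{i'}$, and $u_i=a\leftrightarrow u'_i=a$;
\item[(ii)] $\sigma(u_i)=\sigma(u'_i)$;
\item[(iii)] $D(u_i,u_{i'})\leftrightarrow D(u'_i,u'_{i'})$ and $D(a,u_i)\leftrightarrow D(a,u'_i)$.
\end{enumerate}
Let (iii$'$) be condition (iii) with $E$ in place of $D$. By definition, $\bar u\equiv^0_A\bar u'$ means that (i) and (iii$'$) hold. These two conditions imply (ii), because $R\subseteq A$. Under (ii), conditions (iii) and (iii$'$) are equivalent by~\eqref{eq:cancel}, where we take $u=u'=a$ for the atoms involving $a$. This proves the characterization.

Conditions (i)--(iii) form a formula $\theta_{0,k}$ over $\Gamma$, with one universal quantifier for $a$. Since $\Gamma$ and $H$ have the same universe, we can then set
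\[
\theta_{j+1,k}(\bar x,\bar x'):=\forall y\,\exists y'\,\theta_{j,k+1}(\bar xy,\bar x'y')\ \wedge\ \forall y'\,\exists y\,\theta_{j,k+1}(\bar xy,\bar x'y').\qedhere
\]
\end{claimproof}

By the two claims, it suffices to apply Lemma~\ref{lem:equiv} to $\Gamma$ and $\theta_{p,1}$.
\end{proof}

\subsection{Definable equivalence relations in sparse structures}\label{sec:equiv}

\begin{proof}[Proof of Lemma~\ref{lem:equiv}]
By Theorem~\ref{thm:qe}, we may assume that $\theta$ is quantifier-free and uses only unary relations and unary functions. Each of its atoms either involves at most one of $x,y$, or has the form $f(x)=g(y)$, where $f$ and $g$ are possibly empty compositions of function symbols.

Every Boolean function is a multilinear polynomial with integer coefficients. Apply this to $\theta$ as a function of its atoms. Writing $\mathbf 1[\cdot]$ for truth values, we get
\[
\mathbf 1[\theta(u,v)]=\sum_{j=1}^{J}c_j\cdot\mathbf 1[\alpha_j(u)]\cdot\mathbf 1[\beta_j(v)]\cdot\mathbf 1[\bar f_j(u)=\bar g_j(v)].
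\]
Here the integers $J$ and $c_j$, the quantifier-free formulas $\alpha_j,\beta_j$, and the possibly empty tuples of terms $\bar f_j,\bar g_j$ do not depend on the input. For each $j$, we radix sort the $2n$ tuples $\bar f_j(u),\bar g_j(u)$ for $u\in[n]$. We can then treat them as integers in $[2n]$, with equal tuples receiving the same integer and distinct tuples distinct ones.

We process the elements $1,\dots,n$ in order and declare some of them \emph{leaders}. For each $j$, we maintain an array $T_j$, where $T_j[z]$ is the sum of the leaders $v$ (as integers) that satisfy $\beta_j(v)$ and $\bar g_j(v)=z$. To process $u$, we compute
\[
\sum_{j=1}^J c_j\cdot\mathbf 1[\alpha_j(u)]\cdot T_j[\bar f_j(u)]=\sum_{v\text{ leader}}v\cdot\mathbf 1[\theta(u,v)].
\]
If the result is $0$, we make $u$ a leader and update the arrays. Otherwise, we put $u$ in the class of the element equal to the result.

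\medskip
\textbf{Correctness.}
By induction, the leaders are pairwise inequivalent, so at most one of them is equivalent to $u$. The sum equals that leader if it exists, and $0$ otherwise.

\medskip
\textbf{Time.}
Sorting takes time $\Oh_{\Dc,\theta}(n)$. Each element then needs $\Oh_{\Dc,\theta}(1)$ operations on integers of absolute value $\Oh_{\Dc,\theta}(n^2)$.
\end{proof}

\section{Wrap-up of the model checking algorithm}\label{sec:wrap}

Fix a class $\Cc$ of bounded flip-width, closed under induced subgraphs, and a formula $\varphi$ that uses $\kappa$ colors. After adding an unused free variable if needed, we write $\varphi$ in prenex form
\[\varphi(x_1,\dots,x_k)=Q_{k+1}x_{k+1}\cdots Q_qx_q\ \psi(x_1,\dots,x_q),\]
where $1\le k\le q$ and $\psi$ is quantifier-free. Let $Q_1,\dots,Q_k$ be existential quantifiers.

An \emph{instance} $I=(H;V_1,\dots,V_q)$ is a $\kappa$-colored graph $H$ from $\Cc$ with $q$ further colors, which serve as the ranges of the variables. For $0\le j\le q$, let
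\[\varphi_j(x_1,\dots,x_j):=(Q_{j+1}x_{j+1}\in V_{j+1})\cdots(Q_qx_q\in V_q)\ \psi(x_1,\dots,x_q).\]
Let $\tau$ be given by Theorem~\ref{thm:types} for rank $q$ and $\kappa+q$ colors, and let $\gamma:=(1+\tau)^q$. Note that $\gamma$ depends only on $\Cc$ and $\varphi$. In the next lemma, the width of the cover affects the running time but not the size of the output.

\begin{lemma}\label{lem:shrink}
Suppose we are given the vertex set and the colors of an $n$-vertex instance $I=(H;V_1,\dots,V_q)$, and a near-twin cover $(S,R_0,R)$ of $H$ of width $d$. In time $\Oh_{\Cc,\varphi,d}(n)$, we can compute sets $W_j\subseteq V_j$ for $j\in[q]$, whose union $W$ has size at most $\gamma|R|$, and a map $f\colon V_1\to W_1$, such that the instance $I':=(H[W];W_1,\dots,W_q)$ satisfies the following.
\begin{enumerate}
\item[(a)] For $0\le j\le q$ and $\bar a\in W_1\times\dots\times W_j$, we have $I\models\varphi_j(\bar a)$ if and only if $I'\models\varphi_j(\bar a)$.
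\item[(b)] For $v\in V_1$, we have $I\models\varphi_1(v)$ if and only if $I'\models\varphi_1(f(v))$.
\end{enumerate}
\end{lemma}
\begin{proof}
Set $A_1:=R$. For $j=1,\dots,q$, compute the classes of $\equiv^q_{A_j}$ in the $(\kappa+q)$-colored graph $I$ by Theorem~\ref{thm:compute}. Since $V_j$ is a color, it is a union of classes. Let $W_j$ contain one vertex of each class included in $V_j$, and set $A_{j+1}:=A_j\cup W_j$. For $v\in V_1$, let $f(v)$ be the vertex of $W_1$ with $f(v)\equiv^q_{A_1}v$.

\medskip
\textbf{Time and size.}
We call Theorem~\ref{thm:compute} $q$ times, always with a superset of $R$. By Theorem~\ref{thm:types}, $|A_{j+1}|\le(1+\tau)|A_j|$. Thus $|W|\le|A_{q+1}|\le\gamma|R|$.

\medskip
\textbf{Correctness.}
We prove (a) by downward induction on $j$. For $j=q$, it holds because $\psi$ is quantifier-free and does not mention the ranges. Assume that it holds for some $j\ge1$, and let $\bar a\in W_1\times\dots\times W_{j-1}$. The entries of $\bar a$ lie in $A_j$, and $\varphi_j$ has quantifier rank at most $q$. So the truth of $\varphi_j(\bar a,v)$ in $I$ depends only on the class of $v$ under $\equiv^q_{A_j}$. Therefore
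\begin{align*}
I\models\varphi_{j-1}(\bar a)
&\iff (Q_jv\in V_j)\ \ I\models\varphi_j(\bar a,v)\\
&\iff (Q_jv\in W_j)\ \ I\models\varphi_j(\bar a,v)\\
&\iff (Q_jv\in W_j)\ \ I'\models\varphi_j(\bar a,v)
\iff I'\models\varphi_{j-1}(\bar a).
\end{align*}
For (b), the vertices $v$ and $f(v)$ agree on $\varphi_1$ in $I$, and (a) applies to $f(v)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:phi}, the graphs of $\Cc$ have $c$-linear neighborhood complexity for some~$c$. Set $\delta:=(5\gamma)^{-2}$, and let $d$ be given by Lemma~\ref{lem:cover} for $c$ and $\delta$.

We compute instances $I_1,I_2,\dots$, where the graph of $I_i$ is an induced subgraph $G[U_i]$ with $n_i$ vertices. Only the vertex set and the colors of $I_i$ are stored. We start with $I_1:=(G;V(G),\dots,V(G))$. While $\delta n_i\ge1$, we do the following.
\begin{enumerate}
\item Let $B_i$ consist of $\lceil\delta n_i\rceil$ vertices of $U_i$ with the largest degrees in $G$.
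\item Apply Lemma~\ref{lem:cover} to $G[U_i]$ and $B_i$ to get a near-twin cover of width $d$.
\item Apply Lemma~\ref{lem:shrink} to $I_i$ and this cover to get $I_{i+1}$ and a map $f_i$.
\end{enumerate}
By~\eqref{eq:size} and Lemma~\ref{lem:shrink},
\[n_{i+1}\le5\gamma\delta\,n_i=\sqrt\delta\,n_i.\]
So the loop ends, with an instance $I_t$ that has fewer than $1/\delta$ vertices. We read its edges from $G$. By brute force, we evaluate $\varphi_1$ on the first range of $I_t$, and we look for a tuple satisfying $\varphi_k$ in the product of its first $k$ ranges. We output such a tuple, or report that there is none. Finally, for $i=t-1,\dots,1$, we give each vertex $v$ in the first range of $I_i$ the truth value found for $f_i(v)$ in $I_{i+1}$.

\medskip
\textbf{Correctness.}
Every $G[U_i]$ belongs to $\Cc$. Every $I_i$ has $\kappa+q$ colors, as the new ranges replace the old ones. Hence the same constants are valid in all rounds.

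In $I_1$, the formula $\varphi_k$ is equivalent to $\varphi$, and $\varphi_0$ says that some tuple satisfies $\varphi$. By Lemma~\ref{lem:shrink}(a) with $j=0$, we find a tuple in $I_t$ exactly when $\varphi$ has a satisfying tuple in $G$. By the same item with $j=k$, the tuple we find satisfies $\varphi$ in $G$. If $k=1$, Lemma~\ref{lem:shrink}(b) shows that we obtain the truth value of $\varphi$ at every vertex of $G$.

\medskip
\textbf{Time.}
By Lemma~\ref{lem:schedule} and the discussion after it, steps 1 and 2 take total time $\Oh(m)+\Oh_{\Cc,\varphi}(n)$. Step~3 and the propagation of truth values take total time $\Oh_{\Cc,\varphi}(\sum_i n_i)=\Oh_{\Cc,\varphi}(n)$. Reading the edges of $I_t$ takes time $\Oh(n+m)$, and the brute force takes time $\Oh_{\Cc,\varphi}(1)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:patterns}]
Classes of bounded twin-width or merge-width have bounded flip-width~\cite{Tor23,DT25}. A formula with $k$ free variables can state that they form a copy or an induced copy of a given graph, or that they dominate every vertex. A formula with one free variable can state that every vertex is within distance $k$ of it. We apply Theorem~\ref{thm:main} to these formulas.
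\end{proof}

\paragraph{AI Disclosure.}
This paper, including its proofs, was written by an AI model. It has not been independently verified.

\appendix

\section{VC dimension and majority votes}\label{app:majority}

We use three classical facts about a finite set system of VC dimension at most $d$, whose domain carries a probability measure. Let $\varepsilon>0$.
\begin{itemize}
\item Some $\Oh_{d,\varepsilon}(1)$ points meet every member of measure at least $\varepsilon$~\cite{HW87}.
\item For some $t$ depending only on $d$ and $\varepsilon$, there is a sequence of $t$ points in which the frequency of every member is within $\varepsilon$ of its measure~\cite{VC71}.
\item The dual set system has VC dimension less than $2^{d+1}$~\cite{Ass83}.
\end{itemize}

\begin{proof}[Proof of Lemma~\ref{lem:majority}]
Fix $F\in\Fc$. The system $\{F'\sym F:F'\in\Fc_0\}$ has VC dimension at most $d$. Let $\mu$ be a probability measure on $\Omega$. By the first fact, some $s=s(d)$ points meet every member of this system of measure at least $1/3$. By assumption, some $F'\in\Fc_0$ agrees with $F$ on these points, and so $\mu(F'\sym F)<1/3$.

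As this holds for every $\mu$, the minimax theorem gives a probability measure $\nu$ on $\Fc_0$ such that
\[\nu(\{F'\in\Fc_0:\omega\in F'\sym F\})\le1/3\qquad\text{for every }\omega\in\Omega.\]
By the third fact, the sets measured here form a system of VC dimension less than $2^{d+1}$. Apply the second fact to it with $\varepsilon=1/7$. We get $F_1,\dots,F_t\in\Fc_0$, with $t=t(d)$, such that every $\omega$ lies in $F_i\sym F$ for at most $(1/3+1/7)t<t/2$ indices $i$. Hence $F$ is the majority of $F_1,\dots,F_t$.
\end{proof}

\end{document}
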